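# Characterizing Robust Equilibria in Games Using Revision Sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** An equilibrium is *robust*, in the sense of Kajii and Morris, if it can still be played with high probability whenever the players are very likely to know the game, even if the game is not common knowledge. Necessary and sufficient conditions for robustness have been known only for special supermodular games. We give one for the pure equilibria of almost all finite games, with any number of players and actions. Roughly, an equilibrium is robust iff the players cannot be led away from it by a random sequence of unilateral revisions in which each player is told only her own list of actions and is rational at each of her revisions and at the end. The condition makes no reference to type spaces, and its dual is a complete family of potential-like inequalities. In every finite game, it characterizes the strict equilibria that are strictly robust.

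## 1 Introduction

Halpern and Moses [2007] derive several solution concepts from one knowledge-based program, $\mathbf{EQNF}$. The program tells a player to go ahead with an action if she believes that she is about to play it and that no alternative would serve her better. The solution concept that results depends on the *context*, which describes what the players know and believe. Halpern and Moses point out that the program still makes sense when the game is not common knowledge. But what does it then predict? Suppose that an analyst is nearly certain that the players know the game, and knows nothing else about the context except that there is a common prior. Which equilibria can she rely on?

Kajii and Morris [1997] made this question precise, and called such equilibria *robust*. Strictness is not enough, as Rubinstein's [1989] electronic mail game suggests. Even a unique Nash equilibrium can fail to be robust. Kajii and Morris proved that a unique correlated equilibrium is robust, and so is a $\mathbf p$-dominant equilibrium with $\sum_i p_i<1$. Further sufficient conditions use potentials and their generalizations [Ui, 2001; Morris and Ui, 2005; Oyama and Tercieux, 2009; Nora and Uno, 2014]. Converses have been much harder to obtain. The main one is due to Oyama and Takahashi [2020; 2024], who showed that in supermodular games with two actions per player, an extreme action profile is robust iff it maximizes a monotone potential. To our knowledge, no characterization has been known for general games.

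We give one here. To see the idea, consider the game in Figure 1.

| | $A$ | $B$ |
|---|---|---|
| $A$ | $(1,1)$ | $(0,0)$ |
| $B$ | $(0,0)$ | $(2,2)$ |

*Figure 1: A coordination game.*

Start at $(A,A)$, and let a mediator choose a script. With probability $1/3$, nobody moves. Each of the following has probability $1/6$: only player 1 switches to $B$; only player 2 does; 1 switches and then 2; 2 switches and then 1. A player is told only whether she will switch. If she does, then at that moment her opponent is still playing $A$ with probability $2/3$, so she is indifferent. At the end, each player's action is a best response, given what she was told. Thus, the players can be led away from $(A,A)$ without ever acting irrationally. They cannot be led away from $(B,B)$ in this way. A player would switch only if she were likely to be moving second, and someone has to move first. As is well known, $(B,B)$ is robust and $(A,A)$ is not.

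We show that this reasoning is exactly right in general, provided that a script may ask a player to revise her action any number of times. In almost every finite game, a pure equilibrium is robust iff scripts that lead away from it with a given probability cannot have arbitrarily small regret. No monotonicity or potential is assumed.

In supermodular games, results of this kind are proved by iterated dominance, which is not available in general. Our proof is topological. We first show that scripts correspond to continuous paths of approximate equilibria along which a small set of types may behave arbitrarily. We then arrange copies of a type space around a ring, and show that the approximate equilibria reachable by such paths have fixed-point index 1, unless a "wave" already refutes robustness. If all paths stay near the given equilibrium, rotational symmetry yields a nearby equilibrium of the original type space. If some path escapes, a few types with suitable payoffs can push every equilibrium far away.

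Section 2 gives the definitions. Section 3 states and proves the characterization. Section 4 compares it with earlier conditions and describes its limits.

## 2 Background

### 2.1 Games and Beliefs

Throughout, $\Gamma$ is a game with $n\ge2$ players, finite action sets $A_i$ of size at least 2, and payoffs $u_i$, normalized to lie in $[0,1]$. A *belief* of player $i$ is a distribution on $A_{-i}$; it may be correlated. The *regret* of a pure or mixed action at a belief is the amount by which its expected payoff falls short of the best possible. We fix a *strict* equilibrium $a^*$, so that each $a_i^*$ is the unique best response to $a^*_{-i}$.

We call $\Gamma$ *nondegenerate* if ties can be broken in every direction. That is, whenever the actions in $B\subseteq A_i$ are all best responses to one belief, every sufficiently small $y\in\mathbb R^B$ differs by a constant from $(u_i(b,q))_{b\in B}$ for some belief $q$.

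Almost all games are nondegenerate. To see this, view the vectors $(u_i(b,a_{-i}))_{b\in B}$, modulo constants, as points of $\mathbb R^{|B|-1}$. A tie puts 0 in their convex hull. If 0 is not an interior point, then Carathéodory's theorem, applied in a supporting hyperplane, shows that some set of at most $|B|-1$ of the points is linearly dependent. This happens only for a null set of payoffs. Also, in almost all games, every pure equilibrium is strict.

### 2.2 Elaborations, Contexts, and Robustness

An *elaboration* of $\Gamma$ consists of a countable set of types for each player, a common prior on type profiles, and bounded payoffs $\tilde u_i(a,t)$ that may depend on the type profile $t$. We also call type profiles *states*, and we assume that every type has positive probability. A type $t_i$ is *$\eta$-normal* if
$$\mathbb E\Big[\max_a|\tilde u_i(a,t)-u_i(a)|\ \Big|\ t_i\Big]\le\eta .$$
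Thus, a 0-normal type knows that her payoffs are those of $\Gamma$. In an *$(\varepsilon,\eta)$-elaboration*, all players are $\eta$-normal with probability at least $1-\varepsilon$.

A *profile* $\sigma$ assigns a mixed action to each type. It is an *equilibrium* if every type best responds. Equivalently, in the context where a player's local state consists of her type and an action drawn from $\sigma$, the protocol that plays this action implements $\mathbf{EQNF}$. Let $\mathrm{off}(\sigma)$ be the probability that the action profile is not $a^*$.

The equilibrium $a^*$ is *robust* if, for every $\delta>0$, there is an $\varepsilon>0$ such that every $(\varepsilon,0)$-elaboration has an equilibrium with $\mathrm{off}(\sigma)\le\delta$. It is *strictly robust* if this holds for $(\varepsilon,\varepsilon)$-elaborations (see [Morris, Oyama, and Takahashi, 2023]).

### 2.3 Revision Sequences

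A *revision sequence* is a finite sequence $R$ of action profiles that starts at $a^*$, in which consecutive profiles differ in exactly one player's action. Let $\mathrm{off}(R)$ be 0 if $R$ ends at $a^*$, and 1 otherwise.

Player $i$'s *itinerary* $w_i(R)$ is the list $(w_0,\dots,w_h)$ of her successive actions. It has *checkpoints* $1,\dots,h+1$. Checkpoint $j\le h$ is her $j$th revision, where she *holds* both $w_{j-1}$ and $w_j$. Checkpoint $h+1$ is the end of the sequence, where she holds $w_h$. A *test* for the itinerary is a triple $e=(j,b,b')$ consisting of a checkpoint, an action $b$ held there, and an alternative $b'\in A_i$. Its *gain* in $R$ is
$$G_i(R,e)=u_i(b',a_{-i})-u_i(b,a_{-i}),$$
where $a_{-i}$ is what the others are playing at checkpoint $j$.

For a finitely supported distribution $\mu$ on revision sequences, let $\mathrm{off}(\mu)$ be the expectation of $\mathrm{off}(R)$, and let
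$$\mathrm{Reg}(\mu)=\sum_i\sum_w\ \max_e\sum_{R:\,w_i(R)=w}\mu(R)\,G_i(R,e).$$
Each maximum is nonnegative, since we can take $b'=b$. We have $\mathrm{Reg}(\mu)=0$ iff every action that a player holds is a best response, as $\mathbf{EQNF}$ requires, when her local state is her itinerary and her current checkpoint.

## 3 The Main Results

**Theorem 3.1:** *Let $a^*$ be a strict equilibrium of $\Gamma$. The following are equivalent.*

*(a) $a^*$ is strictly robust.*

*(b) For every $\delta>0$, there is a $c>0$ such that $\mathrm{Reg}(\mu)\ge c$ whenever $\mathrm{off}(\mu)\ge\delta$.*

*(c) For every $\delta>0$, there are a constant $C>0$ and, for each player $i$ and itinerary $w$, a distribution $\lambda_{i,w}$ on the tests for $w$, such that every revision sequence $R$ satisfies*
$$\mathrm{off}(R)\le\delta+C\sum_i\sum_e\lambda_{i,w_i(R)}(e)\,G_i(R,e).$$

*If $\Gamma$ is nondegenerate, these conditions are also equivalent to*

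*(d) $a^*$ is robust.*

For strict equilibria, the two conditions of Kajii and Morris correspond to the two simplest choices of checkpoint. Testing only at the end shows that, if $\mathrm{Reg}(\mu)$ is small, then the final profile is an approximate correlated equilibrium. So (b) holds if $a^*$ is the only correlated equilibrium.

Next, suppose that $a_i^*$ is a best response whenever $a^*_{-i}$ has probability at least $p_i$. Let $g>0$ be the smallest loss from a unilateral deviation at $a^*$. Testing each player's first revision against $a_i^*$ gives
$$\mathrm{Reg}(\mu)\ge g\sum_i\big(\Pr[i\text{ moves first}]-p_i\Pr[i\text{ moves}]\big).$$
If $\sum_ip_i<1$, this is at least $g(1-\sum_ip_i)\,\mathrm{off}(\mu)$, so (b) holds.

The theorem also has consequences that are hard to see from the definition of robustness.

**Corollary 3.2:** *Let $a^*$ be a robust strict equilibrium of a nondegenerate game. Suppose that $a_i^*\in B_i\subseteq A_i$, that $|B_i|\ge2$, and that every belief on $B_{-i}$ has a best response in $B_i$. Then $a^*$ is robust in the game restricted to $\prod_iB_i$.*

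**Proof:** A distribution on revision sequences of the restricted game has the same regret in both games. ∎

**Corollary 3.3:** *Let $a^*$ and $b^*$ be robust strict equilibria of two nondegenerate games with the same players. Then $(a^*,b^*)$ is robust in the game where both are played and the payoffs are averaged.*

**Proof:** Project a distribution $\mu$ onto each of the two games. A test for a projected itinerary gives a test for the original itinerary with half the gain, so each projection has regret at most $2\,\mathrm{Reg}(\mu)$. One of the projections has $\mathrm{off}\ge\mathrm{off}(\mu)/2$. Hence (b) holds in the combined game. ∎

The rest of this section proves Theorem 3.1.

### 3.1 Paths of Approximate Equilibria

A *frame* consists of finite type sets, a common prior, and a designation of each type as *bound* or *free*. Its *cost* is the probability that some player is free. Regrets in a frame are computed using the payoffs of $\Gamma$.

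Let $\Sigma$ be the set of profiles, a product of simplices, and let $\sigma^*$ be the profile in which all types play according to $a^*$. Let $W_\eta$ be the set of profiles at which every bound type has regret less than $\eta$. It is open in $\Sigma$. Let $X_\eta$ be the component of $W_\eta$ that contains $\sigma^*$.

An *$\eta$-response map* is a continuous $f:\Sigma\to\Sigma$ such that, for all $\sigma$ and all bound $t$, the mixed action $f_t(\sigma)$ has regret less than $\eta$ at $t$'s belief under $\sigma$. Its fixed points lie in $W_\eta$. One way to get such a map is the *$\eta$-rule*, which plays each action with probability proportional to $\max(\eta-\text{regret},0)$.

We use two intermediate conditions.

**(P)** For every $\delta>0$, there is an $\eta>0$ such that, in every frame of cost at most $\eta$, we have $\mathrm{off}\le\delta$ throughout $X_\eta$.

**(Q)** There is a $\delta>0$ such that, for every $\eta>0$, some frame of cost at most $\eta$ has an $\eta$-response map whose fixed points all satisfy $\mathrm{off}>\delta$.

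We show that (P) is equivalent to (b) and (c), that (P) implies (a), and that the failure of (P) implies (Q). Finally, (Q) refutes (a) and, in a nondegenerate game, (d).

It is sometimes convenient to have bound types avoid bad actions altogether. Let $\eta<1$ and $\kappa=\sqrt\eta$, and let $\tau$ be a mixed action with regret less than $\eta$. Multiply each $\tau(b)$ by a continuous cutoff that is 1 if $b$ has regret at most $\kappa$ and 0 if $b$ has regret at least $2\kappa$. Normalize to get $\tau'$. By Markov's inequality, the mass before normalizing is at least $1-\kappa$. Hence
$$\tau=(1-\kappa)\tau'+\kappa\tau''$$
for a mixed action $\tau''$. Both $\tau'$ and $\tau''$ depend continuously on $\tau$ and the belief.

To *split* a frame, replace each bound type, independently across players, by a bound copy with probability $1-\kappa$ and a free copy with probability $\kappa$. The bound copy will play $\tau'$ and the free copy $\tau''$. Splitting adds at most $n\kappa$ to the cost. Beliefs and $\mathrm{off}$ depend only on the average play of the two copies.

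**Proposition 3.4:** *Conditions (b), (c), and (P) are equivalent.*

**Proof:** To see that (c) implies (b), apply (c) with $\delta/2$ and average over $\mu$. This gives $\mathrm{off}(\mu)\le\delta/2+C\,\mathrm{Reg}(\mu)$.

*(b) implies (P).* Take a frame of cost at most $\eta$ and a path in $W_\eta$ from $\sigma^*$ to $\sigma$. After splitting, the cost is $O(\sqrt\eta)$, and along the path bound types use only actions with regret at most $2\sqrt\eta$. Choose points $\sigma^0,\dots,\sigma^M$ from the start of the path to its end, so that each type's consecutive mixed actions are within $\eta$ in total variation.

Draw a type profile, and let each player draw an action from $\sigma^s$, independently for each $s$. In stage $s$, let the players in turn replace their $(s-1)$st draws by their $s$th draws. Omitting steps that change nothing, we get a random revision sequence. Its law $\mu$ satisfies $\mathrm{off}(\mu)=\mathrm{off}(\sigma)$.

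Condition on a player's type and all her draws. This fixes her itinerary and the stage of each checkpoint. Her draws tell her nothing about the others, so in stage $s$ her belief is within $n\eta$ of her beliefs under both $\sigma^{s-1}$ and $\sigma^s$. Thus, every test has conditional expected gain $O(\sqrt\eta)$ if she is bound, and at most 1 if she is free. Averaging gives $\mathrm{Reg}(\mu)=O(\sqrt\eta)$, with a constant that depends only on $n$. By (b), $\mathrm{off}(\sigma)<\delta$ once $\eta$ is small.

*(P) implies (c).* Given $\delta$, take $\eta$ from (P). We first allow tests to depend on a clock. A *timed play* starts at $a^*$ and has $N$ rounds of $n$ steps. In the $i$th step of a round, only player $i$ may change her action. A player's *schedule* lists her actions at all times.

Given a distribution on timed plays, form the frame whose types are the schedules. Let $r(x)$ be the largest regret, over all times, of the action prescribed by schedule $x$, conditional on $x$. Make $x$ free if $r(x)\ge\eta$. If $\bar r$ is the sum over players of the expectation of $r$, the cost is at most $\bar r/\eta$.

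Each time determines a pure profile of the frame, and the segment between consecutive profiles lies in $W_\eta$. Indeed, the moving player's belief is constant on the segment, while any other player's regret is convex on it. So (P) shows that the play ends away from $a^*$ with probability at most $\delta+C\bar r$, where $C=\eta^{-2}$. By the minimax theorem, we can assign to each schedule of each player $i$ a distribution $\lambda_i$ on pairs $(s,b')$, consisting of a time and an alternative, such that every timed play $(a^s)$ satisfies
$$\mathbf 1[a^{nN}\ne a^*]\le\delta+C\sum_i\mathbb E_{\lambda_i}\big[u_i(b',a^s_{-i})-u_i(a^s)\big].\tag{1}$$

We now remove the clock. Fix $m$ and $\xi>0$. A schedule with $h\le m$ revisions is given by an itinerary $w$ and the rounds $r_1<\dots<r_h$ of its revisions. It divides time into *spells* $0,\dots,h$, where $w_j$ is played in spell $j$. Any other round $r$ lies inside one spell. For each $b'$, let $E$ be the $\lambda_i$-probability of choosing $b'$ and a time in that spell before the end of round $r$. Let $F$ be the corresponding probability for the rest of the spell.

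Round $E$ and $F$ down to multiples of $\xi$. By Ramsey's theorem, if $N$ is large, there is a set $H$ of $2m+1$ rounds such that, for $r,r_1,\dots,r_h\in H$, the rounded values $\bar E$ and $\bar F$ depend only on $i$, $w$, $b'$, and the spell $j$ containing $r$. Define $\lambda_{i,w}$ by putting weight $\bar E$ on the test $(j,w_j,b')$ for $j\ge1$, and weight $\bar F$ on $(j+1,w_j,b')$ for $j\ge0$. These weights sum to at most 1. Put the remainder on a test with $b'=b$.

Given $R$ with at most $m$ steps, perform its $l$th step in the $2l$th round of $H$. Consider spell $j$ of player $i$. Nobody moves in the first or the last round of $H$ inside this spell. Until the end of the first, the others play as at checkpoint $j$, or play $a^*_{-i}$ if $j=0$. From the end of the last, they play as at checkpoint $j+1$. The probability of choosing $b'$ and a time in between is a difference of two values of $E$, so it is less than $\xi$.

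The terms that we omitted for $j=0$ are deviations from $a^*$, so their gains are not positive. Hence the expected gain of $\lambda_{i,w}$ is at least the $i$th expectation in (1), minus $3\xi(m+1)|A_i|$. Thus, the inequality in (c) holds up to an error $O(\xi)$ for all sequences with at most $m$ steps. The families $(\lambda_{i,w})$ form a compact product of simplices, and each $R$ imposes a closed condition. Letting $\xi\to0$ and then $m\to\infty$ gives (c). ∎

The next lemma says that fixed points can be moved within a component of $W_\eta$.

**Lemma 3.5:** *Suppose that every fixed point of an $\eta$-response map $f$ is joined in $W_\eta$ to a profile with $\mathrm{off}>\delta$. Then there is an $\eta$-response map whose fixed points all satisfy $\mathrm{off}>\delta$.*

**Proof:** Let $V$ be the union of the components of $W_\eta$ that contain a profile with $\mathrm{off}>\delta$. Approximate $f$ by a smooth map into the interior of $\Sigma$. By Sard's theorem, adding a small constant vector makes its fixed points nondegenerate, and hence finite in number. A close enough approximation is still an $\eta$-response map with all its fixed points in $V$. We again call it $f$.

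Each component of $V$ meets the interior of $\Sigma$ in a connected manifold of dimension at least 2. So there is a homeomorphism $\phi$ of $\Sigma$, equal to the identity outside a compact set $K\subseteq V\cap\operatorname{int}\Sigma$, that takes every fixed point to a profile with $\mathrm{off}>\delta$. Choose a continuous $\alpha:\Sigma\to(0,1]$ that is 1 outside $V$ and a small constant on $K$. Let
$$f'(\sigma)=\sigma+\alpha(\sigma)\big(f(\phi^{-1}\sigma)-\phi^{-1}\sigma\big).$$
On $K$, if the constant is small enough, $f'(\sigma)$ lies in $\Sigma$ and has regrets less than $\eta$, because $\sigma$ does. Outside $K$, $f'(\sigma)$ is a convex combination of $f(\sigma)$ and $\sigma$ that puts weight on $\sigma$ only if $\sigma\in W_\eta$. So $f'$ is an $\eta$-response map. Its fixed points are the images under $\phi$ of those of $f$. ∎

### 3.2 Waves and Rings

Since $a^*$ is strict, there is a $\rho\in(0,1)$ with the following property. At any belief that gives probability less than $\rho$ to $a_{-i}\ne a^*_{-i}$, every action other than $a_i^*$ has regret at least $\rho$. Put $\Theta=2n/\rho$.

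Let $\Phi$ be a frame and let $k\ge\Theta$ be an integer. Take positive weights $\omega(c)$ on an interval of integers, which we call *centers*. The *layered frame* has types $(t,x)$, where $t$ is a type of $\Phi$ and $x$ is a *position*. To generate a state, independently draw

- a type profile $(t_i)$ from $\Phi$,
- a center $c$, with probability proportional to $\omega(c)$, and
- offsets $o_1,\dots,o_n$, each uniform on $\{0,\dots,k-1\}$.

Player $i$ then has type $(t_i,c+o_i)$. Copies of free types are free. A type at position $x$ considers possible the centers in $(x-k,x]$, which form her *window*. She interacts only with positions at distance less than $k$. If a profile is the same at all positions, then all beliefs, and the value of $\mathrm{off}$, are as in $\Phi$.

The weights have *tilt* $\theta$ if $\omega(c)=e^{\theta c/k}$. We also allow the centers to range over $\mathbb Z$, where beliefs are defined although there is no prior. In the *ring* of length $p$, centers and positions lie in $\mathbb Z_p$ and the weights are equal.

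Call a position *restless* if some type there gives probability at least $\rho$ to her opponents' not playing $a^*_{-i}$. At a position that is not restless, a best response must be $a_i^*$, and so must the output of the $\gamma$-rule for $\gamma\le\rho$. We need three simple facts.

**(L1)** *Suppose that $\sigma'$ is $\sigma$ shifted by one position, and that a type has regret less than $\gamma$ at both. Then she has regret less than $\gamma+2n/k$ on the segment between them.* Given the center, an opponent's play is an average over $k$ positions, so it moves by at most $1/k$. Hence the belief moves by at most $n/k$.

**(L2)** *Given that the center lies in the window of a restless position, play differs from $a^*$ with probability at least $\rho\pi_0$, where $\pi_0$ is the least probability of a type in $\Phi$.* This holds because, given the center, the opponents' play is independent of a player's own offset.

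**(L3)** *If the tilt on the window of $x$ is $\Theta$, and $a^*$ is played at all positions greater than $x$, then $x$ is not restless.* The center is $x-d$, where $\mathbb E\,d\le k/\Theta$. So some opponent has position at most $x$ with probability at most $(n-1)(1/\Theta+1/k)<\rho$.

Let $\Phi$ have no free types. A *$k$-wave* for $\Phi$ is a profile on $\mathbb Z$, for some tilt $\theta\in[0,\Theta]$, in which every type best responds, $a^*$ is played at all positive positions, and position 0 is restless. We say that $a^*$ is *exposed* if some frame without free types has $k$-waves for infinitely many $k$.

**Lemma 3.6:** *If $a^*$ is exposed, then (P) fails and (Q) holds.*

**Proof:** Let $\Phi$ have $k$-waves for infinitely many $k$. We may assume that, in each wave, any $3k$ consecutive nonpositive positions include a restless one. For suppose that there are $2k$ consecutive positions to the left of 0 that are not restless. Then $a^*$ is played there. Take the rightmost such stretch, and repeat the part of the wave between it and 0 periodically to the left, separating the copies by $2k$ positions at which $a^*$ is played. No type sees two copies, so this is again a wave.

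Given $\eta$, choose a wave with $k>4n/\eta$. Take the layered frame with the tilt of this wave and centers $1,\dots,4kL$, divided into $L$ *blocks* of length $4k$. Make positions $1,\dots,k$ free. The weights are nondecreasing, so the cost is at most $1/L$. Choose $L\ge\max(2,1/\eta)$.

Call a block *disturbed* if one of its last $3k$ positions is restless. By (L2), given that the center is in a disturbed block, play differs from $a^*$ with probability at least $c_1=\rho\pi_0e^{-4\Theta}/4$. Let the *right part* be the shortest final run of blocks that carries at least half the weight, and let the *left part* be the rest. Adjacent blocks differ in weight by a factor of at most $e^{4\Theta}$, so the left part carries at least the fraction $c_2=e^{-4\Theta}/4$. Put $\delta=c_1c_2/2$. This does not depend on $\eta$.

Let $f$ use the $\gamma$-rule for bound types, with $\gamma=\min(\rho,\eta/2)$, and let it prescribe $a^*$ for free types. Let $\sigma$ be a fixed point with $\mathrm{off}(\sigma)\le\delta$. Some block in the right part is not disturbed, so $a^*$ is played at its last $3k$ positions. No type sees both sides of this stretch.

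Leave the right side of the stretch alone. Slide the left side to the left, one position at a time, filling in with $a^*$, until it has passed out through the free positions. Then slide the wave in from the left until its position 0 is the last position of the left part. Since the tilt is constant, regrets move along with the profile, so after each step every bound type has regret less than $\gamma$. By (L1), these steps form a path in $W_\eta$. At its end, every block in the left part is disturbed, so $\mathrm{off}>\delta$.

Since $\sigma^*$ is one such fixed point, (P) fails. Lemma 3.5 gives (Q). ∎

If there are no waves, a short stretch of free types can sweep a whole ring clean.

**Lemma 3.7:** *Suppose that $a^*$ is not exposed. For every frame $\Phi$ and every $\eta>0$, there are $k>4n/\eta$ and $\ell$ with the following property. For all large $p$, if $\ell$ consecutive positions of the ring of length $p$ are made free, then the ring has an $\eta$-response map whose fixed points all lie in $X_\eta$.*

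**Proof:** Form $\Phi^+$ from $\Phi$ as follows. For each free type, add a state of very large weight in which she meets new types. Then declare all types bound. If the formerly free types and the new types play $a^*$, they are all best responding, whatever the others do. The beliefs of the originally bound types are unchanged. Choose $k>4n/\eta$, with $k\ge\Theta$, for which $\Phi^+$ has no $k$-wave.

Let $m$ be an integer with $1/m\le\min(\rho,\eta/2)$. Number the positions of the ring $1,\dots,p$, and put $p_0=p-m-2k$. Make positions $p_0+1,\dots,p$ and $1,\dots,k$ free, so that $\ell=m+3k$. Define auxiliary weights on the integers by
$$\omega(c+1)/\omega(c)=e^{\theta(c)/k},$$
where $\theta(c)$ is 0 for $c\le p_0$, rises to $\Theta$ in $m$ equal steps, and then stays at $\Theta$.

Define $f$ as follows. The copies of the free types of $\Phi$ play $a^*$, as do all types at positions $1,\dots,k$. Every other type applies the $(1/m)$-rule to the belief that she would have under the auxiliary weights, if $a^*$ were played at all positions beyond $p$. For a bound type, this is her true belief. So $f$ is an $\eta$-response map.

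We claim that, for some $m$ and all large $p$, every fixed point plays $a^*$ at all positions greater than $p_0-k$. If not, take counterexamples with $m\to\infty$ and $p_0\to\infty$. In each, let $x$ be the rightmost position at which $a^*$ is not played for sure. Then $x$ is restless under the auxiliary beliefs, so $x\le p-k$ by (L3).

Translate $x$ to 0 and pass to a subsequence along which the profiles converge pointwise and $\theta(x)$ converges. The left boundary recedes to $-\infty$, and the tilt becomes constant. Copies of bound types at positions $k+1,\dots,p$ have regret less than $1/m$, and those beyond $p$ see only $a^*$. So in the limit, every copy of a bound type best responds. Moreover, $a^*$ is played at all positive positions, and a copy of a bound type makes position 0 restless. Letting the new types play $a^*$ gives a $k$-wave for $\Phi^+$, a contradiction.

By the claim, a fixed point can be slid out to the left through positions $1,\dots,k$, filling in with $a^*$, while every bound type keeps regret less than $1/m$. By (L1), this joins it to $\sigma^*$ in $W_\eta$. ∎

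### 3.3 Sufficiency

We use the fixed-point index and its standard properties [Granas and Dugundji, 2003], together with the following classical fact. *Let $p$ be prime, let $\mathbb Z_p$ act on $\Sigma$ by permuting coordinates, and let $f$ commute with the action. If the action is free on an invariant open set $U$, and the fixed points of $f$ in $U$ form a compact set, then $p$ divides the index of $f$ on $U$.*

To prove this, shrink $U$ so that the action is free on its closure. By approximating $f$ and averaging over the group, we may assume that $f$ is smooth, with values in the interior of $\Sigma$. Since the action is free, finitely many smooth equivariant vector fields span the tangent space at each point of $\bar U$. By Sard's theorem, adding a generic small combination of them to $f$ makes the fixed points in $U$ nondegenerate. They then come in orbits of $p$ points of equal index.

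**Proposition 3.8:** *If (P) holds, then $a^*$ is strictly robust.*

**Proof:** Given $\delta$, take $\eta$ from (P). First consider a finite $(\eta/2,\eta/8)$-elaboration. View it as a frame $\Phi$ in which the types that are not $(\eta/8)$-normal are free. By Lemma 3.6, $a^*$ is not exposed. Take the ring given by Lemma 3.7, with $p$ a prime so large that the cost is at most $\eta$. By (P), $\mathrm{off}\le\delta$ throughout its component $X_\eta$.

The set $X_\eta$ is open and closed in $W_\eta$, and a convex combination of $\eta$-response maps is an $\eta$-response map. Hence all $\eta$-response maps have the same index on $X_\eta$. By Lemma 3.7, this index is 1.

Now let each type $(t,x)$, free or not, inherit the payoffs of $t$ in the elaboration. Let $f$ apply the $\gamma$-rule to these payoffs, where $\gamma<\eta/4$. Then $f$ is an $(\eta/2)$-response map that commutes with rotations of the ring. Let $Z$ be the set of its fixed points in $X_\eta$. By (L1), each fixed point is joined in $W_\eta$ to its rotation by one position. So $Z$ is invariant under rotation.

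Suppose that no member of $Z$ is the same at all positions. Then $\mathbb Z_p$ acts freely on a small invariant neighborhood of $Z$, and $p$ divides the index, a contradiction. So some member of $Z$ is the same at all positions. It is a fixed point of the $\gamma$-rule in the elaboration itself, with $\mathrm{off}\le\delta$. Letting $\gamma\to0$ gives an equilibrium with $\mathrm{off}\le\delta$.

Finally, consider a countable $(\eta/4,\eta/8)$-elaboration. Merge each player's types outside a large finite set into one type, replacing payoffs by their conditional expectations. The result is a finite $(\eta/2,\eta/8)$-elaboration, so it has an equilibrium with $\mathrm{off}\le\delta$. This gives a profile of the original elaboration in which all unmerged types best respond. Let the finite sets exhaust the types, and take a pointwise limit along a subsequence. By dominated convergence, the limit is an equilibrium with $\mathrm{off}\le\delta$. ∎

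### 3.4 Necessity

**Proposition 3.9:** *If (P) fails, then $a^*$ is not strictly robust. If, in addition, $\Gamma$ is nondegenerate, then $a^*$ is not robust.*

**Proof:** We first show that (Q) holds. If $a^*$ is exposed, this is Lemma 3.6. Otherwise, take a $\delta$ for which (P) fails. For every $\eta$, there is a frame of cost at most $\eta$ with a path in $W_\eta$ from $\sigma^*$ to a profile with $\mathrm{off}>\delta$. Take the ring given by Lemma 3.7, long enough that its cost is at most $2\eta$. Following the path at all positions at once shows that the ring's component $X_\eta$ contains a profile with $\mathrm{off}>\delta$. Lemmas 3.7 and 3.5 now give (Q).

It remains to turn a response map into an elaboration. Fix $\delta$ as in (Q). For arbitrarily small $\eta$, we have a frame of cost at most $\eta$ and a response map $f$ whose fixed points all satisfy $\mathrm{off}>\delta$. By splitting, and renaming $\eta$, we may assume that for bound $t$, $f_t(\sigma)$ uses only actions with regret at most $\eta$.

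*Bonuses.* Let $r_t(b,\sigma)$ be the regret of action $b$ for a bound type $t$. Define
$$z_t(b,\sigma)=\min\big(r_t(b,\sigma),\eta\big)+\eta\big(f_t(\sigma)(b)-\sigma_t(b)\big).$$
This is continuous, and $|z_t|\le2\eta$.

If $\sigma_t$ is optimal when $z_t(\cdot,\sigma)$ is added to $t$'s expected payoffs, then $\sigma_t=f_t(\sigma)$. For otherwise there are actions $b$ and $b'$ with $f_t(\sigma)(b)>\sigma_t(b)$ and $\sigma_t(b')>f_t(\sigma)(b')$. Since $r_t(b,\sigma)\le\eta$, action $b$ with its bonus earns more than the original maximum payoff. Action $b'$ with its bonus earns less than that maximum. But $\sigma_t$ uses $b'$, a contradiction.

So it suffices to make each free type play $f_t(\sigma)$, and to give each bound type her bonus.

*Computing with types.* Call a type *programmable* if we are free to choose her payoffs. Let such a type share one new state with each of finitely many types of other players, using dummy types for the remaining players. By scaling her payoffs in these states, and setting them to 0 in all other states, we can make her expected payoff from each action any affine function of the mixed actions of the types that she observes. The new states can have arbitrarily small probability, so they affect the observed types arbitrarily little.

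In particular, a programmable type can serve as a threshold gate, which plays one action if an affine function $\psi$ exceeds a threshold and another if it falls below. The average of $N$ gates with equally spaced thresholds is within $1/N$ of the ramp $\min(1,\max(0,\psi))$, however ties are broken. Ramps can copy values from one player's types to another's. Moreover, linear combinations of ramps of affine functions are uniformly dense in the continuous functions on a compact subset of Euclidean space [Cybenko, 1989]. Thus, we can give a programmable type any continuous function of $\sigma$ as her expected payoff from each action, up to an arbitrarily small error that holds in every equilibrium.

This lets us *steer* play. Let $q(\sigma)$ be a continuously varying distribution on the action profiles of some set of players. Divide $[0,1]$ into closed intervals, one for each action profile, with lengths given by $q(\sigma)$. Take $N$ groups of programmable types, each with one type for each of these players. Give a member of group $l$, as her payoff from $b$, minus the distance from $l/N$ to the union of the intervals in which her action is $b$. If the errors are much smaller than $1/N$, all but a bounded number of groups play the profile whose interval contains $l/N$. So the average play of the groups is within $O(1/N)$ of $q(\sigma)$.

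Replace each free type $t$, independently across players, by $N$ equally likely copies. Let $\sigma_t$ denote their average play, and steer them to $f_t(\sigma)$. Give bound types the payoffs of $\Gamma$, except as described next.

*Paying the bonuses in an arbitrary game.* For each bound type $t$ of player $i$ and each action $b$, add $N$ equally likely states, with tiny total probability $\beta$ conditional on $t$. In these states, $t$ meets types of an opponent $j$ who are steered to play $a_j^*$ with probability $\frac12+z_t(b,\sigma)/(4\eta)$. Add $2\eta/\beta$ to $t$'s payoff from $b$ if $j$ plays $a_j^*$, and subtract $2\eta/\beta$ otherwise. This pays the bonus, up to the steering error, and $t$ is $(2\eta|A_i|)$-normal.

*Paying the bonuses in a nondegenerate game.* Here we leave the payoffs of bound types unchanged. Choose $c_0>0$, depending only on $\Gamma$, with two properties.

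1. At any belief, the actions with regret at most $c_0$ are all best responses to some one belief. This is possible by compactness.
2. For every set $B$ of common best responses, there is a continuous map $q_B$ from $[-c_0,c_0]^B$ to beliefs such that $(u_i(b,q_B(y)))_{b\in B}$ differs from $y$ by a constant. By nondegeneracy, we can choose beliefs at the vertices of the cube and interpolate multilinearly.

Put $\nu=2\eta/c_0$ and $y=(1-\nu)z_t(\cdot,\sigma)/\nu$. Let $B_s=\{b:r_t(b,\sigma)\le s\}$, and let $q_t(\sigma)$ be the average of $q_{B_s}(y|_{B_s})$ over $s\in[c_0/2,c_0]$. This is continuous in $\sigma$. Add $N$ equally likely states, with total probability $\nu$ conditional on $t$, in which $t$ meets opponents steered to $q_t(\sigma)$.

If the steering is exact, then $t$'s expected payoff from each action in $B_{c_0/2}$ is $(1-\nu)$ times the sum of its old payoff and its bonus, plus a constant. For small $\eta$, actions outside $B_{c_0/2}$ are optimal neither for the new belief nor for the old belief with bonuses. So $t$ behaves exactly as if she received her bonus.

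*Passing to the limit.* In either construction, let $N\to\infty$, and let the computing errors and the tiny probabilities tend to 0. Every limit point in $\Sigma$ of equilibria is then a fixed point of $f$. Hence, at some finite stage, every equilibrium has $\mathrm{off}>\delta$ conditional on the original states. For small $\eta$, these states have probability at least $1/2$, so every equilibrium has $\mathrm{off}>\delta/2$.

The first construction gives an $(O(\eta),O(\eta))$-elaboration, and the second gives an $(O(\eta),0)$-elaboration, with constants depending only on $\Gamma$. Since $\eta$ is arbitrarily small and $\delta$ is fixed, the proposition follows. ∎

Theorem 3.1 now follows from Propositions 3.4, 3.8, and 3.9, since (a) clearly implies (d).

## 4 Conclusions

Robustness is defined by quantifying over all type spaces and asking for a suitable equilibrium in each. We have shown that, for pure equilibria of almost all games, it suffices to examine the rationality test of $\mathbf{EQNF}$ in one family of contexts, where a player knows her own itinerary and current checkpoint and nothing else. In this sense, revision sequences play the role for robustness that recommended actions play for correlated equilibrium [Aumann, 1987].

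The closest earlier results are the theorem of Oyama and Takahashi [2020] and the *sequential obedience* condition of Morris, Oyama, and Takahashi [2024]. Both concern supermodular games with two actions, where it suffices to consider sequences in which each player switches at most once. Condition (b) extends this idea to arbitrary games. The passage from (b) to (c) parallels the duality for correlated equilibrium of Nau and McCardle [1990]. It also explains the role of potentials. If a game has an exact potential, and every revision is tested against the action just abandoned, then the gains add up to the drop in potential. Condition (c) differs in giving each player a total weight of 1, however long her itinerary is.

Several of our tools have precedents. Types arranged along a line appear in Rubinstein [1989], Carlsson and van Damme [1993], and Morris [2000], and Hofbauer [1999] uses traveling waves to select equilibria. Modifying a map to relocate its fixed points goes back to O'Neill [1953]; Govindan and Wilson [2005] realize such modifications by perturbing games. Players that act as gates are used by Daskalakis, Goldberg, and Papadimitriou [2009]. Hiding the order of moves from players who can see a clock is studied by Jakobsen, Sørensen, and Conitzer [2016].

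The characterization has three limits. It concerns strict equilibria, so it does not cover mixed equilibria or sets of equilibria. The elaborations in Proposition 3.9 use types that react to the play of others. The definition of Kajii and Morris allows this, but we do not obtain necessity for the *canonical* elaborations of Ui [2001], in which abnormal types have dominant actions. Finally, each bound on the length of revision sequences gives a finite linear program, but we prove no bound on the length that is needed. The theorem therefore gives a complete set of certificates for robustness, and not a decision procedure.
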